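\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\fL}{\mathfrak L}
\newcommand{\bR}{\mathbf R}
\newcommand{\bM}{\mathbf M}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bs}{\mathbf s}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Collapse and dispersion of unstable stars]{Unstable relativistic stars with a physical vacuum boundary: collapse to a black hole, dispersion, and the threshold between them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
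In this paper we determine the fate of a class of unstable relativistic stars. We work with the spherically symmetric Einstein--Euler equations for an ideal gas with a physical vacuum boundary. For an open set of static, nearly homogeneous stars we prove:
(i) collapse: small perturbations on one side of a hyperplane stay regular until the whole star is inside a black hole;
(ii) dispersion: small perturbations on the other side expand forever, in a future geodesically complete spacetime;
(iii) threshold behavior: this alternative covers all small perturbations outside a cusp around the hyperplane, the collapse time diverges logarithmically at the threshold, and the black hole mass does not tend to zero;
(iv) connecting orbits: the unstable manifold of the star consists of two solutions which are asymptotically static in the past, one ending in a black hole and the other dispersing.

The results hold for every adiabatic index $1<\gamma\le 7/6$, and for all $7/6<\gamma<4/3$ outside a discrete set.
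\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A relativistic star is a solution, with spatially compact matter, of the Einstein--Euler equations
\begin{equation}\label{EE}
\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\, g=8\pi\big((\rho+p)\,e_0\otimes e_0+p\,g\big),\qquad \operatorname{div}(n e_0)=0,
\end{equation}
written in units $G=c=1$. Here $e_0$ is the four-velocity, $n$ the rest mass density, $\rho$ the energy density and $p$ the pressure. We take the matter to be an ideal gas,
\[
p=(\gamma-1)(\rho-n),\qquad 1<\gamma<\tfrac43 .
\]
For regular solutions the entropy function $p/n^\gamma$ is constant along flow lines, and the sound speed is given by $c_s^2=\gamma p/(\rho+p)$. The star is surrounded by vacuum. On its surface the pressure vanishes, at the rate prescribed by the \emph{physical vacuum} condition
\begin{equation}\label{PV}
c_s^2\approx \text{distance to the surface}.
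\end{equation}

Disconzi, Ifrim and Tataru \cite{DIT} developed the local theory for such boundaries, for a barotropic gas in Minkowski space, as a basic model for stars. The oldest question about the dynamics of relativistic stars comes from two papers of 1939. Oppenheimer and Volkoff \cite{OV} studied equilibria and their instability. Oppenheimer and Snyder \cite{OS} showed that a ball with no pressure collapses to a black hole. The standard account of the origin of black holes joins the two: \emph{an unstable star in equilibrium, when slightly disturbed, collapses to a black hole}. Linear analysis describes only the onset of this process. To reach the horizon one has to follow a large solution of a quasilinear free boundary problem, which might instead bounce, form shocks, or develop a naked singularity.

Our aim is to prove this statement for an open set of stars, and to identify the alternative. Precise statements are in Section~\ref{S:results}; the main features are as follows.
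\begin{enumerate}[label=\alph*)]
\item We prove that arbitrarily small perturbations of a static star lead to a \emph{black hole}. The solution remains regular, from the center to the surface, while the density grows by a factor which can be arbitrarily large.
\item We prove that perturbations of the opposite sign \emph{disperse}.
\item We show that a single linear functional decides between the two outcomes, for all small perturbations outside a cusp. Thus the star sits on the \emph{threshold of black hole formation}.
\item We construct a solution which is \emph{static in the infinite past} and forms a black hole.
\end{enumerate}

\subsection{Comoving coordinates and the good variables}
All solutions in this paper are spherically symmetric. Let $\eps$ be the total rest mass, and label the fluid shells by $r\in[0,1]$ so that the shell $r$ encloses rest mass $\eps r^3$. Inside the star we write
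\[
g=-\eps^{-1}N^2dt^2+S^2dr^2+R^2 g_{\mathbb S^2},\qquad e_0=\sqrt\eps\,N^{-1}\partial_t,\qquad e_1=S^{-1}\partial_r .
\]
Following Misner and Sharp \cite{MS} we set
\begin{equation}\label{mass}
U=e_0R,\qquad \Gamma=e_1R,\qquad m=\tfrac R2\,(1+U^2-\Gamma^2).
\end{equation}
Our stars will have radius close to one, so $\eps$ measures their compactness. Since the ideal gas law is scale invariant, this is only a normalization.

The good independent variable is $x=r^2\in[0,1]$, in which the center and the surface become degenerate endpoints of the same kind. We put
\[
R=r\varphi,\quad U=\sqrt\eps\, r u,\quad m=\eps r^3\mu,\quad n=\frac{3\eps}{4\pi}\sigma,\quad p=\eps n\theta,\quad h=1+\frac{\eps\gamma\theta}{\gamma-1}.
\]
The entropy enters through a time independent function $\kappa$, which we call the \emph{profile}:
\[
\theta=K\sigma^{\gamma-1},\qquad K(x)=(1-x)\big(\tfrac12+\kappa(x)\big).
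\]
The factor $1-x$ encodes \eqref{PV}. The state of the star is the pair $X=(\varphi,u)$. The other quantities are determined at each fixed time by
\begin{equation}\label{con}
\begin{gathered}
\Gamma^2=1+\eps x\Big(u^2-\frac{2\mu}{\varphi}\Big),\qquad \sigma=\frac{\Gamma}{\varphi^2(\varphi+2x\varphi_x)},\qquad S=\frac1{\varphi^2\sigma},\\
3\mu+2x\mu_x=3\Gamma\Big(1+\frac{\eps\theta}{\gamma-1}\Big),\qquad (\log N)_x=-\frac{\eps(\sigma\theta)_x}{\sigma h},
\end{gathered}
\end{equation}
with $\mu$ bounded and $N=1$ at $x=1$. The evolution equations are
\begin{equation}\label{evo}
\left\{\begin{aligned}
&\varphi_t=Nu,\\
&u_t=-N\Big(\frac{\mu}{\varphi^2}+3\eps\varphi\sigma\theta+\frac{2\Gamma\varphi^2}{h}(\sigma\theta)_x\Big).
\end{aligned}\right.
\end{equation}
In Section~\ref{S:spacetime} we check that a solution of \eqref{con}--\eqref{evo} gives a solution of \eqref{EE}, with a Schwarzschild exterior.

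\subsection{Scaling and the homologous flow}
Throughout we write
\[
q=4-3\gamma\in(0,1).
\]
For $\eps=0$ the equations are Newtonian. If also $\kappa=0$, they have the classical homologous solutions $X=(\lambda,\dot\lambda)$, where
\begin{equation}\label{hom}
\ddot\lambda=\lambda^{q-2}-\lambda^{-2}.
\end{equation}
The equilibrium $\lambda=1$ is a saddle with exponents $\pm\sqrt q$. Its unstable manifold consists of two orbits $\lambda_\pm$, on which
\begin{equation}\label{hom-energy}
\dot\lambda^2=\frac2\lambda-\frac{2(\lambda^{q-1}-q)}{1-q}.
\end{equation}
The orbit $\lambda_+$ grows linearly in time, while $\lambda_-$ reaches zero in finite time.

The following heuristic explains the difficulty. A horizon appears when $\lambda\approx\eps$. During the collapse, inhomogeneities are amplified by the factor $\lambda^{-3/2}$. Relativistic corrections create inhomogeneities of size $\eps$, which therefore become large well before the horizon forms. Corrections of size $\eps^2$, on the other hand, are harmless. The key observation is that the first order correction is \emph{affine in $x$}, so it contains only two growing modes. One is a time translation. The other can be cancelled by choosing the slope of the profile $\kappa$.

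\subsection{Function spaces}
Let $w=x(1-x)$ and $w_j=x^{3/2}w^j$. We denote by $X^j$ the completion of the polynomials in the norm
\[
\|f\|_j^2=\sum_{i=0}^j\int_0^1 w_i\,|\partial^if|^2\,dx,\qquad \partial=\partial_x,
\]
and we set $\H^j=X^{j+1}\times X^j$. Our phase space is $\H^k$, with $k=20$; we do not try to optimize this. By a \emph{solution} we mean a solution of \eqref{con}--\eqref{evo} which is continuous in time with values in $\H^k$, and has $\varphi,\sigma,\Gamma>0$. In particular, solutions contain no shocks and satisfy \eqref{PV}.

\subsection{The main results}\label{S:results}
We first name the two outcomes.

\begin{definition}
A solution \emph{collapses} if it exists up to a time $t_*$ at which the surface of the star is a trapped sphere. It \emph{disperses} if it exists for all $t\ge0$, with $\varphi\approx 1+t$ and $\sigma\approx(1+t)^{-3}$, and the corresponding spacetime is future causally geodesically complete.
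\end{definition}

In the first case the spacetime has a complete future null infinity and an event horizon, and at time $t_*$ the entire star is inside the black hole; see Section~\ref{S:spacetime}.

\begin{theorem}[Collapse or dispersion]\label{T:main}
There is a set $\mathcal E\subset(\frac76,\frac43)$, which can accumulate only at $\frac43$, such that for each $\gamma\in(1,\frac43)\setminus\mathcal E$ there are $a\in\R$ and $\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, and let $\kappa$ be any profile with
\begin{equation}\label{profile}
\|\kappa-\eps a x\|_{C^{2k}}\le\eps^2 .
\end{equation}
Then there exist a static solution $X_*=(\varphi_*,0)$ with $\|\varphi_*-1\|_{k+1}\lesssim\eps$, numbers $\Lambda,\delta_0>0$, and a bounded linear functional $\ell\ne0$ on $\H^k$, so that the following holds. Assume that
\begin{equation}\label{cusp}
0<\|Y\|_{\H^k}\le\delta_0,\qquad |\ell(Y)|\ge\|Y\|_{\H^k}^{3/2}.
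\end{equation}
Then the unique solution with data $X_*+Y$
\begin{enumerate}[label=\alph*)]
\item collapses if $\ell(Y)<0$, with $t_*=\Lambda^{-1}\log\dfrac1{|\ell(Y)|}+O(1)$;
\item disperses if $\ell(Y)>0$.
\end{enumerate}
\end{theorem}

Every direction outside the hyperplane $\ker\ell$ satisfies \eqref{cusp} at small amplitude. The data obey $2m/R=O(\eps)$, so they are far from containing a trapped sphere. The black hole carries the whole mass of the data, which tends to the mass of the static star as $Y\to0$. A mass gap together with a logarithmic lifetime is what is known as type~I critical behavior.

\begin{theorem}[Connecting orbits]\label{T:orbits}
For each star $X_*$ in Theorem~\ref{T:main} there are two solutions, defined for all $t\le0$, with $\|X(t)-X_*\|_{\H^k}\lesssim e^{\Lambda t}$. In the future one of them collapses and the other disperses.
\end{theorem}

These results have the following limits.
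\begin{itemize}
\item The stars are nearly homogeneous. Their temperature vanishes at the surface but their density does not, so the barotropic gases of \cite{DIT} are not covered.
\item Spherical symmetry is essential, since homogeneous compressible stars are also convectively unstable \cite{Pekeris}.
\item We follow the collapse until the star is inside the horizon, and do not describe the singularity in the matter.
\item We make no claim about perturbations violating \eqref{cusp}, and we do not know whether $\mathcal E$ is empty.
\end{itemize}

\subsection{Historical comments}
The linear instability of relativistic stars was analyzed by Chandrasekhar \cite{Chandra}, whose first example was a homogeneous ball with constant adiabatic index. The stars in Theorem~\ref{T:main} are close to that example. The picture of collapse from an unstable equilibrium is developed in \cite{HTWW}. Rigorous linear results, including the turning point principle, are due to Had\v zi\'c, Lin and Rein \cite{HLR,HL}. For Newtonian stars Jang \cite{Jang} proved nonlinear instability, in the sense of escape from a small neighborhood. Numerical studies find unstable stars at the threshold of black hole formation \cite{RRK,NC}. To our knowledge, no static star with a prescribed equation of state had been proved to collapse under small perturbations.

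Trapped surfaces for fluids with pressure were obtained from specially prepared, nonstatic data by Alfes and M\"uller zum Hagen \cite{AM} and by Burtscher and LeFloch \cite{BL}. There are also explicit time dependent balls of uniform density \cite{TW,Bondi}, for which the equation of state is not prescribed but read off from the metric. For collisionless matter, Andr\'easson and Rein \cite{AR} proved collapse near the Oppenheimer--Snyder solution. Black holes with a complete regular past were constructed in \cite{Dafermos,Andreasson} for scalar fields and collisionless matter. The sensitivity of collapse to inhomogeneity is known from the naked singularities of Christodoulou \cite{Christo}, and it also underlies the Newtonian construction of Guo, Had\v zi\'c and Jang \cite{GHJ}.

For the local theory of physical vacuum boundaries we refer to \cite{CS,JM,IT,DIT}, to \cite{Luczak} for the linearized relativistic ideal gas, and to \cite{Makino} for the Einstein--Euler equations near equilibrium. Global expanding solutions were constructed in \cite{HJ} and, in special relativity, in \cite{DHL}.

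Several of our tools are borrowed. The flow \eqref{hom} and the polynomial normal modes of the homogeneous star are classical \cite{Sterne,Rosseland}. Commuting with $\partial_x$ while raising the weight is the method of Jang and Masmoudi \cite{JM}. The damping produced by expansion is used as in \cite{HJ}. The unstable manifold is obtained by the parameterization method \cite{CFL}, and the argument in Section~\ref{S:exit} is of the type introduced by Guo and Strauss \cite{GS}.

\subsection{Outline of the paper}
Section~\ref{S:spacetime} passes from the reduced equations to spacetimes. In Section~\ref{S:structure} we rescale around a homologous solution and isolate the top order terms. Section~\ref{S:energy} contains local well-posedness and one energy identity, which is then used in three different regimes. The static stars and their unstable manifolds are constructed in Section~\ref{S:static}. In Section~\ref{S:tuning} we study the first relativistic correction and choose the profile. Sections~\ref{S:collapse} and~\ref{S:disp} treat collapse and dispersion. In Section~\ref{S:exit} we show that the perturbations in \eqref{cusp} follow the unstable manifold, which completes the proofs.

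Implicit constants may depend on $\gamma$, but never on $\eps$. Analytic maps between Banach spaces are real analytic.

\section{The spacetime}\label{S:spacetime}

\begin{proposition}\label{P:spacetime}
Consider a solution of \eqref{con}--\eqref{evo} with $\Gamma>U$. Then \eqref{EE} holds inside the star. The interior can be joined to a region of the Schwarzschild spacetime of mass $M=m|_{r=1}$, and the resulting metric is $C^{1,1}$ and solves \eqref{EE}.
\end{proposition}

\begin{proof}
By Section~\ref{S:structure} each time derivative costs one level in the scale $\H^j$, so all quantities are $C^4$ in $(t,x)$. The metric is regular at the center because $S=\varphi$ there.

Let $\mathsf a=e_1\log N$ and $\mathsf b=e_0\log S$, so that $[e_0,e_1]=\mathsf a e_0-\mathsf b e_1$. Since $nR^2S$ and $p/n^\gamma$ do not depend on $t$, the reduced equations amount to \eqref{mass} and
\begin{equation}\label{MS1}
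\begin{aligned}
e_0\rho&=-(\rho+p)(\mathsf b+2U/R),& e_1p&=-(\rho+p)\mathsf a,\\
e_1m&=4\pi R^2\rho\,\Gamma,& e_0U&=\mathsf a\Gamma-m/R^2-4\pi Rp .
\end{aligned}
\end{equation}
The first line is the Euler system. Put $\Delta=e_0m+4\pi R^2pU$. Differentiating \eqref{mass} along $e_0$, and applying the commutator to $R$, we get
\[
e_0\Gamma-\mathsf aU=e_1U-\mathsf b\Gamma=-\frac{\Delta}{R\Gamma}.
\]
Applying the commutator to $m$ then gives $e_1\Delta+\mathsf a\Delta=-4\pi R(\rho+p)\Delta/\Gamma$. As $\Delta=0$ at the center, $\Delta\equiv0$. Differentiating \eqref{mass} along $e_1$, we arrive at
\begin{equation}\label{MS2}
e_0\Gamma=\mathsf aU,\qquad e_1U=\mathsf b\Gamma,\qquad e_1\Gamma=\mathsf bU+m/R^2-4\pi R\rho .
\end{equation}
Together with the equation for $e_0U$, these are the components of the Einstein equations in the $(e_0,e_1)$ plane. The angular components follow from the Euler system and the Bianchi identity, since $dR\ne0$.

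On the surface $p=0$, so $M$ is constant. In ingoing Eddington--Finkelstein coordinates $(\mathsf v,R)$, take the timelike hypersurface with the given $R$ as a function of proper time, and with $e_0\mathsf v=1/(\Gamma-U)$. It has the same induced metric as the surface of the star. The normal derivative of $R$ on it is $\Gamma$. Its acceleration $\mathsf a'$ satisfies $e_0U=\mathsf a'\Gamma-M/R^2$, so $\mathsf a'=\mathsf a$. Hence the second fundamental forms also agree, and the glued metric is $C^{1,1}$ in Gaussian normal coordinates \cite{Israel}.
\end{proof}

The initial slice is continued to spatial infinity in the Schwarzschild region. Suppose now that the solution collapses, so that $R<2M$ on the surface at time $t_*$. We discard the causal future of this last sphere. What remains contains the whole future of the initial slice in the part of $\{R\ge2M\}$ outside the star. Thus future null infinity is complete. The slices $t=\mathrm{const}$ are spacelike, so a signal from the star at time $t_*$ could leave it only after the surface has crossed $R=2M$. Hence the star lies in the black hole region. The outgoing null rays from the last sphere stay in vacuum and end at the curvature singularity $R=0$.

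\section{Function spaces and the structure of the equations}\label{S:structure}

\subsection{Weighted spaces}
Define
\[
\cL_jf=w_j^{-1}\partial(w_{j+1}f)=w f_x+\big((j+\tfrac52)(1-x)-(j+1)x\big)f,\qquad \cL=\cL_0\partial .
\]
The eigenfunctions of $\cL$ are the Jacobi polynomials for the weight $w_0$, with eigenvalues $-i(i+\frac52)$. They are orthogonal in every $X^j$, and $\|f\|_j\approx\|(1-\cL)^{j/2}f\|_0$. Moreover
\begin{equation}\label{commute}
\partial^j\cL=\cL_j\partial^{j+1}-j(j+\tfrac52)\,\partial^j .
\end{equation}

For nonlinear estimates we work near one endpoint at a time, with $d$ the distance to it. Let $\fL^t=d^{\,t}L^2(dx/d)$, and say that $f$ has \emph{type} $(j,s)$ if $\partial^jf\in\fL^{s-j}$. Then $X^j$ consists of the functions of type $(j,s_j)$ at both ends, where $s_j=\frac j2-\frac54$ at $x=0$ and $s_j=\frac j2-\frac12$ at $x=1$.

\begin{lemma}\label{L:product}
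Let $3\le s<j-1$. Functions of type $(j,s)$ are $C^2$ and form a Banach algebra. Multiplication by $d$ raises $s$ by one. A product of two or more derivatives of such functions, each of order between $1$ and $j$, and of total order $I\in\{j,j+1\}$, belongs to $\fL^{s+1-I}$.
\end{lemma}

\begin{proof}
By Hardy's inequality $\partial^if$ is bounded for $i<s$, and lies in $\fL^{s-i}$ for $s<i\le j$. For $s<i<j$ it also lies in $d^{s-i}L^\infty$. For $i=s$ these two bounds hold with any negative exponent. This gives the $C^2$ bound and the statement about multiplication by $d$.

In a product, at most one factor has order $j$. If no factor has order $\ge s$, the product is bounded. If exactly one does, its order is at most $I-1$. If two or more do, the product is in $\fL^t$ for every $t<2s-I$. In each case it lies in $\fL^{s+1-I}$. The algebra property follows.
\end{proof}

\subsection{Rescaled equations}
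Let $\lambda(t)$ be one of the solutions $1,\lambda_+,\lambda_-$ of \eqref{hom}; we call it the background. Set
\[
H=\dot\lambda/\lambda,\qquad \varpi=\lambda^{q-1},\qquad \Omega=\sqrt\varpi/\lambda,\qquad V=\max(1,\lambda^{-1/2}).
\]
Here $\varpi$ is the size of the temperature, $\Omega$ the acoustic frequency, and $V\ge\sqrt\varpi$ the size of the velocity. We introduce unknowns $(\eta,y)$ by
\[
\varphi=\lambda\psi,\quad \psi=1+\eta,\quad u=\dot\lambda\psi+y,
\]
and write $\nu=y/V$, $v_0=\dot\lambda/V$ and $v=u/V=v_0\psi+\nu$. The number $\eps$ enters through
\[
\eps_1=\eps\varpi,\qquad \eps_2=\eps(\dot\lambda^2-2/\lambda),\qquad b_1=\eps V^2,\qquad b_2=\eps/\lambda .
\]
We only consider $\lambda\ge\eps$. Then $\eps_1,\eps_2$ are small, by \eqref{hom-energy}. The parameters $b=(b_1,b_2,v_0)$ stay in a compact set, but $b_1,b_2$ are not small near the horizon. We treat all these parameters as independent, and collect the small quantities in
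\[
\bs=(\eta,\nu,\eps_1,\eps_2,\kappa)\in \H^j\times\R^2\times C^{2k}.
\]

With $\Sigma=\lambda^3\sigma$, $\Theta=K\Sigma^{\gamma-1}$ and $\Xi=\psi+2x\psi_x$, the relations \eqref{con} become
\begin{equation}\label{con2}
\begin{gathered}
\Gamma^2=1+x\big(\eps_2+b_1(v^2-v_0^2)-2b_2(\mu/\psi-1)\big),\qquad \Sigma=\frac\Gamma{\psi^2\Xi},\qquad h=1+\frac{\gamma\eps_1\Theta}{\gamma-1},\\
\mu=\cI\Big[\Gamma\Big(1+\frac{\eps_1\Theta}{\gamma-1}\Big)\Big],\qquad N=\frac{e^\chi}h,\qquad \chi=-\frac{\eps_1}{\gamma-1}\int_x^1\frac{K_x\Sigma^{\gamma-1}}{h}\,dx',
\end{gathered}
\end{equation}
where $\cI f(x)=3\int_0^1f(x\tau^2)\tau^2d\tau$. At $\bs=0$ we have $\Gamma=\Sigma=\mu=N=1$, for every $b$. Define $\bR,\bM_0,\bM_1,\bQ$ by
\[
\eps_1\bR=(N-1)v,\qquad \bM_0+\eps_1\bM_1=N\big(\mu\psi^{-2}+3\eps_1\psi\Sigma\Theta\big),
\]
with $\bM_0$ independent of $\eps_1$, and
\[
\bQ=-2N\Gamma\psi^2h^{-1}(K\Sigma^\gamma)_x-b_2\bM_1-b_1v_0\bR .
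\]
Then \eqref{evo} takes the form
\begin{equation}\label{evo2}
\left\{\begin{aligned}
&\eta_t=\lambda^{-1}(y+\eps_1V\bR),\\
&y_t=-Hy-\ddot\lambda\psi-\lambda^{-2}\bM_0+\lambda^{q-2}\bQ .
\end{aligned}\right.
\end{equation}
For $\eps=0$ and $\kappa=0$, its linearization at $(\eta,y)=0$ is given by the operator
\begin{equation}\label{lin}
\cA(t)(\eta,y)=\Big(\lambda^{-1}y,\ -Hy+3\lambda^{-2}\eta+\lambda^{q-2}(2\gamma\cL+1-3\gamma)\eta\Big).
\end{equation}

\begin{lemma}\label{L:structure}
Let $10\le j\le k+2$. For $\bs$ small, uniformly in $b$, the relations \eqref{con2} have a unique solution with $\mu$ near $1$. The maps $\bR,\bM_1$ are analytic in $(\bs,b)$ with values in $X^j$, and $\bQ$ is analytic with values in $X^{j-1}$. The map $\bM_0$ is analytic with values in $X^j$ even for $(\eta,\nu)\in X^j\times X^j$. Furthermore
\begin{equation}\label{top}
\begin{aligned}
\partial^{j+1}\bR&=\alpha_1\partial^{j+1}\nu+\alpha_2\,w\,\partial^{j+2}\eta+G_1,\\
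\partial^{j}\bQ&=\alpha_3\,\cL_j\partial^{j+1}\eta+\alpha_4\,w\,\partial^{j+1}\nu+G_2 .
\end{aligned}
\end{equation}
Here $(G_1,G_2)$ is analytic with values in $L^2(w_{j+1})\times L^2(w_j)$. The coefficients $\alpha_i$ are analytic with values in $C^1$, already for $(\eta,\nu)\in\H^{10}$. We have $\alpha_3=2\gamma$ at $\bs=0$, and $\alpha_4=O(b_1)$.
\end{lemma}

\begin{proof}
Write $s=s_j$, and suppose first that $\mu\in X^{j+1}$ is given. By Lemma~\ref{L:product} the various functions have the following types:
\[
\begin{array}{c|ccccc}
 & \nu & \psi,\mu,\chi & \Xi,\Sigma & \Gamma & \Theta,h,N\\ \hline
x=0 & (j,s) & (j+1,s+\frac12) & (j,s+\frac12) & (j,s+\frac12) & (j,s+\frac12)\\[2pt]
x=1 & (j,s) & (j+1,s+\frac12) & (j,s-\frac12) & (j,s) & (j,s+\frac12)
\end{array}
\]
We have $2x\,\partial^{j+1}\cI f=3\partial^jf-(2j+3)\partial^j\cI f$. With Hardy's inequality, this shows that $\cI$ is bounded on $X^j$, and maps functions with the types of $\Gamma$ into $X^{j+1}$.

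At $\bs=0$, the derivative in $\mu$ of the equation for $\mu$ is $f\mapsto f+b_2\cI(xf)$. This is a compact perturbation of the identity, both on $X^j$ and on $X^{j+1}$. It is injective, since $2xf_x+3f=-3b_2xf$ has no bounded solution other than zero. The implicit function theorem now gives $\mu\in X^{j+1}$. When $\eps_1=0$ the equation does not contain $\eta_x$, and can be solved in $X^j$ for $\eta\in X^j$. The mapping properties follow. All operations used here and below are bounded multilinear maps, or compositions with analytic functions in Banach algebras, so the dependence is analytic.

It remains to prove \eqref{top}. For $t\in\R$, regard $\Sigma^t=T(\Gamma,\psi,\Xi)$ as a function of three variables. We compute $\partial^{j+1}(KT)$ modulo $L^2(w_j)=\fL^{s-j}$. Terms with two or more differentiated factors among $\Gamma,\psi,\Xi$ can be dropped by Lemma~\ref{L:product}; at $x=1$ we use here that terms of total order $j+1$ carry the factor $K$. Terms with one factor can be dropped if its order is below $j$, or if it is $\partial^j\Gamma$ or $\partial^j\psi$. We are left with
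\[
K\big(T_\Xi\,\partial^{j+1}\Xi+T_\psi\,\partial^{j+1}\psi+T_\Gamma\,\partial^{j+1}\Gamma\big)+(j+1)K_xT_\Xi\,\partial^j\Xi .
\]
Now $\partial^i\Xi=2x\partial^{i+1}\psi+(2i+1)\partial^i\psi$ and $T_\psi=(2+O(x))T_\Xi$. Also $w\,\partial^{j+1}\psi$ and $w\,\partial^{j+1}\mu$ can be dropped. Hence
\begin{equation}\label{KT}
\partial^{j+1}(K\Sigma^t)=-t(1+2\kappa)\frac{\Sigma^t}{\Xi}\,\cL_j\partial^{j+1}\eta+t\,b_1\frac{xK\Sigma^tv}{\Gamma^2}\,\partial^{j+1}\nu\quad\text{mod } L^2(w_j).
\end{equation}

For $\bQ$ we use \eqref{KT} with $t=\gamma$. The factor $N\Gamma\psi^2/h$, the function $K\Sigma^\gamma$, and $\bM_1,\bR$ all have type $(j,s)$. So the other terms in $\partial^j\bQ$ lie in $L^2(w_j)$, and $\alpha_3=2\gamma(1+2\kappa)N\Gamma\psi^2\Sigma^\gamma/(h\Xi)$.

Finally, $\bR$ is the product of $v$ and an analytic function of $(\chi/\eps_1,\Theta,\eps_1)$. We use \eqref{KT} with $t=\gamma-1$, and note that $\partial^{j+1}\eta$ and $\partial^{j+1}\chi/\eps_1$ lie in $L^2(w_{j+1})$.
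\end{proof}

\section{Energy estimates and well-posedness}\label{S:energy}

\subsection{The top order system}
By \eqref{top}, the pair $J=(\partial^{k+1}\eta,\partial^ky)$ solves a system of the form
\begin{equation}\label{model}
\left\{\begin{aligned}
&\partial_tJ_1=a_1\partial J_2+a_3w\,\partial J_1+F_1,\\
&\partial_tJ_2=a_2\cL_kJ_1+a_4w\,\partial J_2+F_2,
\end{aligned}\right.
\end{equation}
with $F$ in the space $\mathsf H=L^2(w_{k+1})\times L^2(w_k)$, and with
\[
a_1=\frac{1+\eps_1\alpha_1}\lambda,\qquad a_2=\lambda^{q-2}\alpha_3,\qquad a_3=\frac{\eps_1V\alpha_2}{\lambda},\qquad a_4=\frac{\lambda^{q-2}\alpha_4}V .
\]
Note that $|a_3a_4|\lesssim\eps_1a_1a_2$.

\begin{lemma}\label{L:linear}
Assume that the $a_i$ are Lipschitz in $(t,x)$, with $a_1,a_2>0$ and $|a_3a_4|<a_1a_2$, and let $F\in L^\infty\mathsf H$. For data in $\mathsf H$, the system \eqref{model} has a unique distributional solution in $L^\infty \mathsf H$. It is continuous in time, and the derivative of
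\[
\int_0^1\frac{a_2}{a_1}w_{k+1}J_1^2+w_kJ_2^2\,dx
\]
may be computed by integrating by parts, with no boundary terms.
\end{lemma}

\begin{proof}
Let $\mathsf D J=(\partial J_2,\cL_kJ_1)$, which is skew-symmetric on $C_c^\infty(0,1)$. Suppose that $J$ and $\mathsf DJ$ are in $\mathsf H$. Then $w_{k+1}J_1$ has limits at the endpoints, and these must vanish. Hardy's inequality gives $J_1\in L^2(w_k)$ and $J_2\in L^2(w_{k-1})$. Hence the errors produced by cutting off near the endpoints tend to zero. So $\mathsf D$, on its maximal domain, is skew-adjoint with core $C_c^\infty$.

Let $\vartheta=(a_4-a_3)/(2a_2)$, $\bar a=(a_3+a_4)/2$ and $\tilde J=(J_1+\vartheta J_2,J_2)$. Then \eqref{model} becomes
\[
\mathsf A^{-1}\partial_t\tilde J=\mathsf D\tilde J+\mathsf B\tilde J+\tilde F,\qquad \mathsf A=\begin{pmatrix}a_1+a_2\vartheta^2w&\bar a\\ \bar aw&a_2\end{pmatrix},
\]
with $\mathsf B$ bounded on $\mathsf H$. The operator $\mathsf A$ is symmetric on $\mathsf H$ and Lipschitz in $t$. It is positive, as its determinant is $a_1a_2-a_3a_4w$.

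Since $\mathsf D$ does not depend on $t$, mollification in time places a solution in the domain of $\mathsf D$. By Friedrichs' lemma the resulting errors tend to zero in $L^2\mathsf H$. Thus every solution is a limit of Lipschitz functions with compact support in $(0,1)$, whose source terms also converge. This yields the energy identity, uniqueness and continuity. Existence follows by duality, as the adjoint problem has the same form.
\end{proof}

\subsection{Well-posedness}
We use the time dependent norms
\[
\tn{(\eta,y)}_j=\|\eta\|_{j+1}+\varpi^{-1/2}\|y\|_j\gtrsim\|(\eta,\nu)\|_{\H^j}.
\]

\begin{proposition}\label{P:lwp}
There is $A_0>0$ so that the following holds. If at some time $\tn{(\eta,y)}_k+\eps_1+|\eps_2|+\|\kappa\|_{C^{2k}}\le A_0$, then \eqref{evo2} has a unique solution with these data. Its lifespan is bounded below, locally uniformly with respect to the initial time.
\end{proposition}

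\begin{proof}
Let $\Pi$ be the orthogonal projection onto pairs of polynomials of degrees at most $k$ and $k-1$. The $\H^k$ norm is equivalent to $|\Pi(\eta,y)|+\|J\|_{\mathsf H}$. On a short time interval, consider the set $\mathcal K$ of functions $(\tilde\eta,\tilde y)$ which take the given data and satisfy
\[
\tn{(\tilde\eta,\tilde y)}_k\le C_1A_0,\qquad \|\partial_t(\tilde\eta,\tilde y)\|_{\H^{k-1}}\le C_2 .
\]
It is convex and compact in $C_t\H^{k-1}$. Given an element of $\mathcal K$, define $(\eta,y)$ as follows. Its top derivatives $J$ solve \eqref{model}, with $a_i$ and $F$ evaluated at $(\tilde\eta,\tilde y)$. The derivative $\partial_t\Pi(\eta,y)$ is the projection of the right side of \eqref{evo2}, evaluated at $(\tilde\eta,\tilde y)$.

Lemma~\ref{L:linear} gives the first bound in the definition of $\mathcal K$, if $C_1$ is large and the interval is short. Integrating \eqref{model} once in $x$ and using Hardy's inequality gives the second, with $C_2$ independent of the time derivative of $(\tilde\eta,\tilde y)$.

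Along a convergent sequence in $\mathcal K$ the $a_i$ converge in $C^1$. The sources $F$ are bounded in $\mathsf H$, and they converge as distributions because the right side of \eqref{evo2} converges in $\H^{k-2}$. By uniqueness in Lemma~\ref{L:linear} our map is continuous, and Schauder's theorem gives a solution. It is continuous in $\H^k$ by Lemma~\ref{L:linear}. Uniqueness follows from Proposition~\ref{P:energy} below, applied with $k-1$ in place of $k$.
\end{proof}

\subsection{The energy identity}
Let $(\eta,y)$ be a solution. Let $(\bar\eta,\bar y)\in\H^{k+1}$ solve \eqref{evo2} up to an error $f=(f_1,f_2)\in\H^k$, and denote the difference by $(\delta\eta,\delta y)$. Our control parameters are
\[
A=\tn{(\eta,y)}_k+\tn{(\bar\eta,\bar y)}_{k+1}+\eps_1+|\eps_2|+\|\kappa\|_{C^{2k}},\qquad B=A+b_1+b_2 .
\]
The first has to be small. The second is only bounded; it measures the deviation from the linear flow \eqref{lin}. Given weights $c_j(t)\approx\lambda^{-1}+\varpi$, we define
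\[
E_j=\int_0^1w_j\big(|\partial^j\delta y|^2+c_j|\partial^j\delta\eta|^2\big)+\varpi\beta_jw_{j+1}|\partial^{j+1}\delta\eta|^2\,dx,\qquad E=\sum_{j=0}^kE_j .
\]
Here $\beta_j=2\gamma$ for $j<k$, and $\beta_k=\alpha_3/(1+\eps_1\alpha_1)$ is evaluated at $(\eta,y)$. We have
\begin{equation}\label{coercive}
\tn{(\delta\eta,\delta y)}_k\lesssim\varpi^{-1/2}E^{1/2},\qquad \|\delta\eta\|_k+\|\delta\nu\|_k\lesssim\lambda^{1/2}E^{1/2}.
\end{equation}
Set $|f|=\|f_2\|_k+(\lambda^{-1}+\varpi)^{1/2}\|f_1\|_k+\varpi^{1/2}\|f_1\|_{k+1}$ and $\omega_j=\gamma(j+1)(2j+3)-1$.

\begin{proposition}\label{P:energy}
If $A$ is small, then for $0\le j\le k$
\begin{equation}\label{energy}
\frac{dE_j}{dt}=L_j+O\Big(\big(B(\Omega+\lambda^{-3/2})+\|\partial_t\beta_k\|_{L^\infty}\big)E+E^{1/2}|f|\Big),
\end{equation}
where
\begin{align*}
L_j=\int_0^1 & w_j\Big(-2H|\partial^j\delta y|^2+\dot c_j|\partial^j\delta\eta|^2+\frac2\lambda\Big(c_j+\frac3\lambda-\omega_j\varpi\Big)\partial^j\delta\eta\,\partial^j\delta y\Big)\\
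&-(1-q)H\varpi\beta_jw_{j+1}|\partial^{j+1}\delta\eta|^2\,dx .
\end{align*}
\end{proposition}

\begin{proof}
For the linear flow \eqref{lin}, with $\beta_j=2\gamma$, the identity \eqref{commute} and an integration by parts give exactly $dE_j/dt=L_j$. We estimate the remaining terms using Lemma~\ref{L:structure} and \eqref{coercive}.

\emph{Gravity.} The difference of the values of $\bM_0$ equals $-2\delta\eta$, up to an error of size $B(\|\delta\eta\|_k+\|\delta\nu\|_k)$ in $X^k$. This error contributes $O(B\lambda^{-3/2}E)$.

\emph{Pressure.} The differences of the values of $\bQ$ in $X^{k-1}$, and of $G_2$ in $L^2(w_k)$, equal their Newtonian linear parts up to $O(B\varpi^{-1/2}E^{1/2})$. The same bound holds for the terms in which a difference of coefficients $\alpha_i$ multiplies top derivatives of $(\bar\eta,\bar\nu)$; this is where $\H^{k+1}$ is used. Since $\lambda^{q-2}\varpi^{-1/2}=\Omega$, these terms contribute $O(B\Omega E)$.

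\emph{Lapse.} The differences of the values of $\bR$ in $X^k$, and of $G_1$ in $L^2(w_{k+1})$, are $O(\varpi^{-1/2}E^{1/2})$, and so are the corresponding coefficient terms. They carry the factor $\eps_1V/\lambda$, and the weights of $\delta\eta$ in $E$ are $O(V^2)$. They therefore contribute $O(\eps_1V^2\lambda^{-1}\varpi^{-1/2}E)=O(b_1\Omega E)$.

\emph{Principal part.} For $j=k$ we apply Lemma~\ref{L:linear} to the difference. By the choice of $\beta_k$, the terms with $a_1$ and $a_2$ add up to
\[
2\lambda^{q-2}\int\alpha_3\,\partial(w_{k+1}J_1J_2)\,dx=-2\lambda^{q-2}\int\partial\alpha_3\,w_{k+1}J_1J_2\,dx=O(A\Omega E).
\]
The coefficients $a_3,a_4$ are $O(B\Omega)$ in $C^1$, and $\partial(ww_j)=O(w_j)$. So after an integration by parts they contribute $O(B\Omega E)$.
\end{proof}

\section{Static stars and their unstable manifolds}\label{S:static}

In this section the background is $\lambda=1$. We write \eqref{evo} as $X_t=F(X;\eps,\kappa)$. By Lemma~\ref{L:structure}, $F$ is analytic near $X=(1,0)$, $\eps=0$, $\kappa=0$, as a map from $\H^j$ to $\H^{j-1}$ for $10\le j\le k+2$. Its derivative at that point is
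\[
\cA_0(\eta,y)=\big(y,(2\gamma\cL+q)\eta\big).
\]
On constants $\cA_0$ has eigenvalues $\pm\sqrt q$. We denote the corresponding eigenvectors by $\mathbf e^\pm=(1,\pm\sqrt q)$ and the dual functionals by $\ell^\pm$. On the other Jacobi polynomials $2\gamma\cL+q<0$, so the eigenvalues are imaginary and nonzero. Hence $\cA_0:\H^j\to\H^{j-1}$ is invertible, and for integers $i\ge2$ we have
\begin{equation}\label{resolvent}
\|Z\|_{\H^j}+i\|Z\|_{\H^{j-1}}\lesssim\|(i\sqrt q-\cA_0)Z\|_{\H^{j-1}} .
\end{equation}

\begin{proposition}\label{P:W}
For small $(\eps,\kappa)$ there are a static solution $X_*$, a number $\Lambda=\sqrt q+O(\eps+\|\kappa\|_{C^{2k}})$, and a function
\[
W(z)=X_*+z\mathbf e+O(z^2)\in\H^{k+2},
\]
defined for $z$ in a fixed neighborhood of zero, such that $W(ze^{\Lambda t})$ solves \eqref{evo}. All of these are analytic in $(z,\eps,\kappa)$. Moreover:
\begin{enumerate}[label=\alph*)]
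\item There is a functional $\ell$ on $\H^{k-1}$ with $\ell(\mathbf e)=1$ and $\ell\circ DF(X_*)=\Lambda\ell$. It tends to $\ell^+$ as $(\eps,\kappa)\to0$.
\item For $(\eps,\kappa)=0$, the function $W$ parametrizes the orbits $\lambda_\pm$, where $\pm z>0$.
\item Along $\kappa=\eps ax$, the derivative $\partial_\eps W|_{\eps=0}$ is affine in $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
The implicit function theorem gives $X_*$, and its second component vanishes because $N>0$. We look for $W(\delta z)=X_*+\delta Z(z)$, where $Z=\sum_{i\ge1}Z_iz^i$ satisfies
\[
\ell^+(Z_1)=1,\qquad \sum_i\big(\|Z_i\|_{\H^{k+2}}+i\|Z_i\|_{\H^{k+1}}\big)<\infty .
\]
The equation to be solved for $(\Lambda,Z)$ is
\[
\Lambda z\partial_zZ-\delta^{-1}F(X_*+\delta Z)=0 .
\]
Expand $F$ into bounded multilinear terms. We see that the left side is analytic in $(\Lambda,Z,\delta,\eps,\kappa)$, with values in the space of series with $\ell^1$ coefficients in $\H^{k+1}$. At $(\delta,\eps,\kappa)=0$ a solution is $(\sqrt q,z\mathbf e^+)$. The linearization there,
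\[
(\Lambda',Z')\mapsto\Lambda'\mathbf e^+z+\sum_i(i\sqrt q-\cA_0)Z_i'z^i,
\]
is invertible by \eqref{resolvent} and the simplicity of the eigenvalue $\sqrt q$. We apply the implicit function theorem and fix a small $\delta$.

The operator $\Lambda-DF(X_*):\H^k\to\H^{k-1}$ is a small perturbation of $\sqrt q-\cA_0$, and it annihilates $\mathbf e=Z_1$. So it has index zero and a one dimensional cokernel, which gives (a). For $(\eps,\kappa)=0$ the whole construction can be carried out within constants, which gives (b).

For (c), note that the linearization \eqref{lin} around a homologous solution preserves affine functions. The derivative of the equations with respect to $\eps$ at such a solution is also affine. Indeed, by \eqref{con} the first variations of $\Gamma,\sigma,\mu,h,N$ are affine in $x$, and that of $\sigma\theta$ is quadratic, so that of $(\sigma\theta)_x$ is affine. The linear equations for the $\eps$-derivatives of $X_*,\Lambda,Z$ can thus be solved within affine functions, and their solution is unique.
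\end{proof}

We fix a small number $z_0>0$, independent of $\eps$, whose size is determined in Section~\ref{S:exit}. We normalize time on $\lambda_\pm$ so that $(\lambda_\pm,\dot\lambda_\pm)(0)=W(\pm z_0)|_{(\eps,\kappa)=0}$. In Sections~\ref{S:tuning}--\ref{S:disp} constants may depend on $z_0$.

\section{The linearized equation and the choice of the profile}\label{S:tuning}

In this section and the next the background is $\lambda=\lambda_-$. Thus $V=\lambda^{-1/2}$ and $b_1=b_2$, and by \eqref{hom-energy}
\[
v_0=-\sqrt2+O(\lambda^q),\qquad |\eps_2|+\eps\lesssim\eps_1=\eps\lambda^{q-1}.
\]
Since $\lambda^qb_2=\eps_1$, the system \eqref{evo2} can be written as
\begin{equation}\label{Phi}
\partial_t(\eta,\nu)=\lambda^{-3/2}\Phi(\bs;b_2,v_0,\lambda^q),
\end{equation}
where $\Phi=(\Phi_1,\Phi_2)$ is given by $\Phi_1=\nu+\eps_1\bR$ and
\[
\Phi_2=-\tfrac12v_0\nu+(1-\lambda^q)\psi-\bM_0-2\lambda^qN\Gamma\psi^2h^{-1}(K\Sigma^\gamma)_x-\eps_1(\bM_1+v_0\bR).
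\]
This map is analytic, and it \emph{vanishes at $\bs=0$} for all values of the other arguments. Differentiating in $\eps$ along $\kappa=\eps ax$ therefore gives the equation for the first relativistic correction,
\begin{equation}\label{first}
\partial_t(\eta^1,\nu^1)=\lambda^{-3/2}D_\bs\Phi(0;0,v_0,\lambda^q)\big[\eta^1,\nu^1,\varpi,\dot\lambda^2-2/\lambda,ax\big].
\end{equation}
Let $(\eta^1,\nu^1)$ be the solution which for $t\le0$ is the $\eps$-derivative of $W(-z_0e^{\Lambda t})$. By Proposition~\ref{P:W}(c) it is affine in $x$, so \eqref{first} is a system of ordinary differential equations, solvable up to $\lambda=0$. The coefficient of $x$ satisfies a closed $2\times2$ system. The constant term satisfies another one, with a source which involves $\lambda^q$ times the coefficient of $x$.

Let $s=-\log\lambda$. By \eqref{lin}, for large $s$ both systems have the form
\begin{equation}\label{ode}
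\frac{d\xi}{ds}=\big(\mathsf M+O(e^{-qs})\big)\xi+O(e^{\varsigma s}),\qquad \mathsf M=\begin{pmatrix}0&1/\sqrt2\\ 3/\sqrt2&1/2\end{pmatrix}.
\end{equation}
The eigenvalues of $\mathsf M$ are $\frac32$ and $-1$. By Levinson's theorem \cite[Chapter 3]{CL}, the homogeneous system has solutions asymptotic to $e^{3s/2}$ and $e^{-s}$ times the eigenvectors. Variation of constants then shows the following, for $-1<\varsigma<\frac32$:
\begin{equation}\label{dichotomy}
c[\xi]=\lim_{s\to\infty}e^{-3s/2}\xi_1(s)\ \text{ exists, and if } c[\xi]=0 \text{ then } \xi=O(e^{\varsigma s}).
\end{equation}

For the coefficient of $x$ we may take $\varsigma=1-q$. Its limit $c[\xi]$ is an affine function of $a$, and we denote the slope by $c(\gamma)$.

\begin{lemma}\label{L:slope}
The function $c(\gamma)$ is real analytic on $(1,\frac43)$, and it is positive on $(1,\frac76]$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the $a$-derivative of the coefficient of $x$ in $\eta^1$. The profile $\kappa=\eps ax$ adds $\eps a(4x-2)$ to $\bQ$. So \eqref{lin} gives
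\[
\ddot\zeta+2H\dot\zeta+\big((10\gamma-1)\Omega^2-3\lambda^{-3}\big)\zeta=4\Omega^2 .
\]
Introduce the acoustic time $d\tau=\Omega\,dt$. By \eqref{hom-energy},
\[
s_\tau^2=Q(s):=2e^{qs}-\frac{2(1-qe^{(q-1)s})}{1-q},
\]
and therefore
\begin{gather}
s_{\tau\tau}=q\big(e^{qs}-e^{(q-1)s}\big),\label{s-eq}\\
\zeta_{\tau\tau}+(10\gamma-4)\zeta=\tfrac{1+q}2\,s_\tau\zeta_\tau+3(e^{qs}-1)\zeta+4 .\label{zeta-eq}
\end{gather}
The $\eps$-derivative of $\Lambda$ affects only the constant term of $\eta^1$. Hence, by Proposition~\ref{P:W}, $\zeta$ is analytic in $e^{\sqrt qt}$ near zero. Equivalently, it is analytic in $s$ at $s=0$.

In the variable $s$, equation \eqref{zeta-eq} reads
\[
Q\zeta''+\tfrac12\big(Q'-(1+q)Q\big)\zeta'+(10\gamma-1-3e^{qs})\zeta=4 .
\]
We have $Q=qs^2+O(s^3)$, and $Q>0$ for $s>0$. Thus $s=0$ is a regular singular point, with indicial polynomial $qi^2+10\gamma-4$, which is positive for integers $i$. The analytic solution is therefore unique, and depends analytically on $\gamma$. For complex $\gamma$ near the real interval, the equation converges exponentially and locally uniformly to $\zeta''-\frac12\zeta'-\frac32\zeta=0$ as $s\to\infty$. So $e^{-3s/2}\zeta$ converges locally uniformly in $\gamma$, and its limit $c(\gamma)$ is analytic.

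Now let $\gamma\le\frac76$, that is, $q\ge\frac12$. Normalize $\tau$ so that $s=\sum_{i\ge1} s_i\mathsf z^i$ with $\mathsf z=e^{\sqrt q\tau}$ and $s_1=1$. Equation \eqref{s-eq} says that $q(i^2-1)s_i$ is the coefficient of $\mathsf z^i$ in
\[
\sum_{l\ge2}\frac{q\,(q^l-(q-1)^l)}{l!}\,s^l .
\]
Since $q\ge1-q$, induction gives $s_i\ge0$. By \eqref{zeta-eq} and another induction, all Taylor coefficients of $\zeta$ in $\mathsf z$ are nonnegative, and the first one is $\zeta_0=4/(10\gamma-4)>0$.

The function $\zeta$ is analytic along the positive $\mathsf z$ axis up to the collapse time. By Pringsheim's theorem its series converges on this whole interval. So $\zeta\ge\zeta_0$ for all $s$, and in particular $c(\gamma)\ge0$. But $\zeta$ solves \eqref{ode} with $\varsigma=-q$. If $c(\gamma)=0$, then \eqref{dichotomy} would give $\zeta\to0$, a contradiction.
\end{proof}

We let $\mathcal E$ be the zero set of $c(\gamma)$. It has the properties stated in Theorem~\ref{T:main}.

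\begin{proposition}\label{P:approx}
Let $\gamma\notin\mathcal E$. There are $a,t_0\in\R$ such that, for small $\eps$ and $\kappa$ as in \eqref{profile}, there is an approximate solution $(\bar\eta,\bar\nu)$ of \eqref{Phi} on $\{t\ge0,\ \lambda\ge\eps\}$ with these properties:
\begin{enumerate}[label=\alph*)]
\item It is affine in $x$, with coefficients of size $O(\eps\lambda^{q-1})$.
\item Its error in \eqref{Phi} is $O(\lambda^{-3/2}\cdot\eps^2\lambda^{q-2})$ in $\H^k$.
\item At $t=0$ the corresponding state is $W(-z_0e^{\Lambda\eps t_0})+O(\eps^2)$ in $\H^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $a$ so that $c[\xi]=0$ for the coefficient of $x$ in $(\eta^1,\nu^1)$. By \eqref{dichotomy} this coefficient is $O(\lambda^{q-1})$. The constant term then also solves \eqref{ode} with $\varsigma=1-q$.

Time translation of $\lambda$ gives a solution of the homogeneous system which is constant in $x$ and has $\eta=H\sim-\sqrt2\,e^{3s/2}$. We add $t_0$ times this solution to $(\eta^1,\nu^1)$, with $t_0$ chosen to cancel $c[\xi]$ for the constant term. Let $(\bar\eta,\bar\nu)$ be $\eps$ times the sum. Then (a) follows from \eqref{dichotomy}, and (c) from the analyticity of $W$.

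The corresponding $\bar\bs$ has size $O(\eps_1)$ at every level of regularity. As $\Phi$ vanishes at $\bs=0$,
\[
\Phi(\bar\bs;b_2,v_0,\lambda^q)=D_\bs\Phi(0;0,v_0,\lambda^q)\bar\bs+O(\eps_1^2+b_2\eps_1)\quad\text{in }\H^k .
\]
Here $\eps_1^2\le b_2\eps_1=\eps^2\lambda^{q-2}$, and replacing $\kappa$ by $\eps ax$ costs $O(\eps^2)$. Now (b) follows from \eqref{first}.
\end{proof}

\section{Collapse}\label{S:collapse}

\begin{proposition}\label{P:collapse}
In the setting of Proposition~\ref{P:approx}, let $\eps$ be small and assume that
\[
\|X(0)-W(-z_0e^{\Lambda\eps t_0})\|_{\H^k}\le\eps^2 .
\]
Then the solution exists up to the time $t_*$ at which $\lambda_-=\eps$, and it collapses.
\end{proposition}

\begin{proof}
Since $0<q<1$, we can fix an exponent $\varrho$ with
\[
\max\Big(\frac{3+q}2,\,2-\frac q2\Big)<\varrho<2 .
\]
We compare the solution with $(\bar\eta,\bar y)$ from Proposition~\ref{P:approx}. Fix also $\varrho'\in(\varrho,2)$. Our bootstrap assumption is
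\begin{equation}\label{boot}
\tn{(\delta\eta,\delta y)}_k\le(\eps/\lambda)^{\varrho}\,\eps^{2-\varrho'} .
\end{equation}
It holds with room to spare at $t=0$. Together with Proposition~\ref{P:approx}(a), it gives
\[
A\lesssim\eps\lambda^{q/2-1}+(\eps/\lambda)^\varrho\eps^{2-\varrho'} .
\]
For $\lambda\ge\eps$ this tends to zero with $\eps$. For $t\ge0$ we have $dt\approx\lambda^{1/2}|d\lambda|$, and hence
\begin{equation}\label{integrable}
\int\Omega\,dt\approx\int\lambda^{q/2}\frac{d\lambda}\lambda\lesssim1,\qquad \int B\lambda^{-3/2}dt\lesssim\int_\eps^1\Big(A+\frac\eps\lambda\Big)\frac{d\lambda}\lambda\lesssim1 .
\end{equation}

We apply Proposition~\ref{P:energy} with $c_j=3/\lambda+\varpi$. The coefficient $\beta_k$ is an analytic function of $(\bs,b)$, with $(\eta,\nu)\in\H^{k-1}$, and it is constant when $\bs=0$. By \eqref{Phi} we have $\partial_t\bs=O(\lambda^{-3/2}A)$ at this level of regularity, while $\partial_tb=O(\lambda^{-3/2})$. So $\|\partial_t\beta_k\|_{L^\infty}\lesssim\lambda^{-3/2}A$.

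Next we bound $L_j$, using $H=-\sqrt2\lambda^{-3/2}+O(\Omega)$. Write $\mathsf y=\partial^j\delta y$ and $\mathsf h=(3/\lambda)^{1/2}\partial^j\delta\eta$. The cross terms which contain $\varpi$ are $O(\Omega E)$. The other terms which contain $\varpi$ equal $(1-q)|H|$ times the corresponding parts of $E_j$. Up to $O(\Omega E)$, the rest is the integral against $w_j$ of
\[
|H|\big(2\mathsf y^2+2\sqrt6\,\mathsf y\mathsf h+\mathsf h^2\big)\le4|H|(\mathsf y^2+\mathsf h^2).
\]
Thus $\sum L_j\le(4|H|+C\Omega)E$. The constant $4$ matches the growth rate $\lambda^{-3/2}$ of the worst mode in \eqref{ode}.

Proposition~\ref{P:approx}(b) gives $|f|\lesssim\lambda^{-2}\cdot\eps^2\lambda^{q-2}$. Therefore
\[
\frac d{dt}\big(\lambda^2E^{1/2}\big)\le C\big(\Omega+B\lambda^{-3/2}\big)\lambda^2E^{1/2}+C\eps^2\lambda^{q-2}.
\]
Initially $E^{1/2}\lesssim\eps^2$. By Gronwall's inequality, \eqref{integrable} and \eqref{coercive},
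\[
\tn{(\delta\eta,\delta y)}_k\lesssim\eps^2\lambda^{-(3+q)/2}\Big(1+\int_\lambda^1\tilde\lambda^{q-3/2}d\tilde\lambda\Big)\lesssim\eps^2\lambda^{-\varrho}=(\eps/\lambda)^\varrho\eps^{2-\varrho}.
\]
For small $\eps$ this improves \eqref{boot}. By Proposition~\ref{P:lwp} the solution exists until $\lambda=\eps$, and $A=o(1)$ uniformly as $\eps\to0$.

In particular $\psi,\mu,\Sigma,\Gamma=1+o(1)$ and $U\le0$ throughout. At time $t_*$,
\[
\frac{2m}R=\frac{2\eps x\mu}{\lambda\psi}=2x\,(1+o(1)).
\]
So $U<-\Gamma$ for $x\ge\frac23$. These spheres, which include the surface, are trapped.
\end{proof}

\section{Dispersion}\label{S:disp}

\begin{proposition}\label{P:disp}
Let $\eps$ be small, let $\|\kappa\|_{C^{2k}}\lesssim\eps$, and assume that $\|X(0)-W(z_0)\|_{\H^k}\le\eps$. Then the solution disperses.
\end{proposition}

\begin{proof}
Now the background is $\lambda=\lambda_+\approx1+t$. Thus $V=1$, $H>0$, and
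\[
\lambda^{-3/2}\le\Omega=\lambda^{(q-3)/2}\in L^1(0,\infty).
\]
We apply Proposition~\ref{P:energy} with $(\bar\eta,\bar y)=0$ and $c_j=3/\lambda+\varpi$, under the bootstrap assumption that $A$ is small. All of $\eps_1,\eps_2,b_1,b_2,\kappa$ are $O(\eps)$, so $|f|\lesssim\eps\lambda^{q-2}=\eps\Omega\sqrt\varpi$.

Since $\|y\|_k\lesssim\sqrt\varpi$, the equations \eqref{evo2} give $\|\partial_t(\eta,y)\|_{\H^{k-1}}\lesssim\Omega$. The time derivatives of the parameters are also $O(\Omega)$, so $\|\partial_t\beta_k\|_{L^\infty}\lesssim\Omega$. The cross terms in $L_j$ are $O(\Omega E)$, and the others are at most $-(1-q)HE_j$. As $\dot\varpi=-(1-q)H\varpi$, we obtain
\[
\frac d{dt}(E/\varpi)^{1/2}\le C\Omega\big((E/\varpi)^{1/2}+\eps\big).
\]
Hence $\tn{(\eta,y)}_k\lesssim\eps$, which closes the bootstrap. The solution is global, with $\varphi\approx1+t$, $\sigma\approx(1+t)^{-3}$, $\Gamma,N\approx1$ and $|U|\lesssim\sqrt\eps$.

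To prove completeness we use the Kodama field $\mathsf K=\Gamma e_0-Ue_1$ \cite{Kodama}. It is continuous and uniformly timelike, and outside the star it is the static Killing field. Let $P$ be the tangent of a future directed causal geodesic, and put $\mathsf E=-g(\mathsf K,P)$. Outside the star $\mathsf E$ is constant. Inside, $\mathsf E\approx P^0$, where $P^0,P^1$ are the components along $e_0,e_1$. By \eqref{MS1}, \eqref{MS2} and $\mathsf KR=0$,
\[
P(\mathsf E)=-4\pi R(\rho+p)P^0P^1 .
\]
Thus $|d\log\mathsf E/dt|\lesssim(1+t)^{-2}$ inside the star.

Extend $t$ continuously to the exterior as a function of Schwarzschild time. Along the surface, Schwarzschild time is comparable to proper time. So $P(t)\approx\sqrt\eps\,\mathsf E$ everywhere, and $\mathsf E$ is bounded along the geodesic. The causal future of a point meets $\{t\le t_1\}$ in a compact set, so $t\to\infty$ along any inextendible causal geodesic. Its affine length is therefore infinite.
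\end{proof}

\section{Leaving the equilibrium and proof of the main results}\label{S:exit}

We return to the background $\lambda=1$, and write $\|\cdot\|$ for the $\H^k$ norm.

\begin{proposition}\label{P:exit}
Let $z_0$, $\eps$ and $\kappa$ be sufficiently small, and let $z_1\in[z_0/2,2z_0]$. Suppose that $\delta=\|Y\|$ is sufficiently small and $|\ell(Y)|\ge\delta^{3/2}$. Define $T$ by $|\ell(Y)|e^{\Lambda T}=z_1$. Then the solution with data $X_*+Y$ exists on $[0,T]$, and
\[
\|X(T)-W(z_1\operatorname{sgn}\ell(Y))\|\lesssim\delta^{1/4}.
\]
\end{proposition}

\begin{proof}
The constants in this proof do not depend on $z_0$. Let $z(t)=\ell(Y)e^{\Lambda t}$ and $D=X-W(z(t))$. Then $\|D(0)\|\lesssim\delta$ and $|\ell(D(0))|\lesssim\delta^2$. We also have $T\lesssim\log(1/\delta)$ and $\delta e^{\Lambda T/2}\lesssim\delta^{1/4}$. We make the bootstrap assumption
\begin{equation}\label{boot2}
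\|D(t)\|\le C_1\delta e^{\Lambda t/2}.
\end{equation}

Apply Proposition~\ref{P:energy} with $W(z(t))$ as the reference solution, so that $f=0$. For $j\ge1$ take $c_j=\omega_j-3>0$; then $L_j=0$. Both $B$ and $\|\partial_t\beta_k\|_{L^\infty}$ are $O(\iota)$, where
\[
\iota=z_0+\eps+\|\kappa\|_{C^{2k}}+C_1\delta^{1/4}.
\]
Also $\frac d{dt}\ell^-(D)=-\sqrt q\,\ell^-(D)+O(\iota\|D\|)$. Hence $E^\flat=\sum_{j=1}^kE_j+|\ell^-(D)|^2$ satisfies $dE^\flat/dt\le C\iota\|D\|^2$, and so
\[
(E^\flat)^{1/2}\lesssim(1+C_1\sqrt\iota)\,\delta e^{\Lambda t/2}.
\]

For the unstable component we use Proposition~\ref{P:W}(a) and the analyticity of $F$:
\[
\frac d{dt}\ell(D)=\Lambda\ell(D)+O\big((|z(t)|+\|D\|)\|D\|\big).
\]
Integrating, and using \eqref{boot2} and $|z(t)|\le2z_0$, we get
\[
|\ell(D)|\lesssim\big(\delta^{1/4}+C_1z_0+C_1^2\delta^{1/4}T\big)\,\delta e^{\Lambda t/2}.
\]

The sum $\sum_{j\ge1}E_j$ controls $D$ modulo constants, and $\ell$ is close to $\ell^+$. Therefore $\|D\|^2\approx E^\flat+|\ell(D)|^2$. We choose $C_1$ large, then $z_0,\eps,\kappa$ small, and then $\delta$ small. The two estimates improve \eqref{boot2}, and Proposition~\ref{P:lwp} continues the solution up to time $T$.
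\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:orbits}]
Fix $z_0$ as in Proposition~\ref{P:exit}, and then $a,t_0$ as in Proposition~\ref{P:approx}. Let $\eps$ be small and let $\kappa$ satisfy \eqref{profile}. Take $X_*,\Lambda,\ell$ from Proposition~\ref{P:W}. Finally choose $\delta_0$ so small that the error in Proposition~\ref{P:exit} is at most $\eps^2$.

If $\ell(Y)<0$, use Proposition~\ref{P:exit} with $z_1=z_0e^{\Lambda\eps t_0}$. Then $X(T)$ satisfies the hypothesis of Proposition~\ref{P:collapse}, and the solution collapses. This takes a bounded additional time, because $\lambda_-$ reaches zero in finite time, which gives the formula for $t_*$. If $\ell(Y)>0$, take $z_1=z_0$ and apply Proposition~\ref{P:disp}. In both cases $\Gamma>U$ throughout, so Proposition~\ref{P:spacetime} provides the spacetime. This proves Theorem~\ref{T:main}.

For Theorem~\ref{T:orbits}, take the solutions $W(-z_0e^{\Lambda(t+\eps t_0)})$ and $W(z_0e^{\Lambda t})$ for $t\le0$. They converge to $X_*$ at the stated rate, and Propositions~\ref{P:collapse} and~\ref{P:disp} describe their futures.
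\end{proof}

\end{document}
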